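\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}

\newcommand{\A}{{\mathbb{A}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\F}{{\mathbb{F}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Gm}{{\mathbb{G}_m}}
\newcommand{\cB}{{\mathcal{B}}}
\newcommand{\cG}{{\mathcal{G}}}
\newcommand{\cK}{{\mathcal{K}}}
\newcommand{\cL}{{\mathcal{L}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\fa}{{\mathfrak{a}}}
\newcommand{\fc}{{\mathfrak{c}}}
\newcommand{\fm}{{\mathfrak{m}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
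\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Brou\'e's Conjecture for finite reductive groups]{Brou\'e's Conjecture
for principal blocks of finite reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Brou\'e's abelian defect group conjecture, in its geometric form, for
principal $\ell$-blocks of finite reductive groups in non-defining
characteristic. The hypothesis on $\ell$ is the one that occurs in James'
Conjecture for Iwahori--Hecke algebras; for a simple group of Lie type and
$\ell\geq 5$ it holds whenever the Sylow $\ell$-subgroups are abelian. The main
step is the disjointness of the cohomology of suitable Deligne--Lusztig
varieties, predicted by Brou\'e, Malle and Michel, which we obtain with integral
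coefficients. The proof has two ingredients:
\begin{itemize}
\item a wall-crossing rule for the extension groups between the cohomology
complexes of two Deligne--Lusztig varieties, and
\item a Wronskian, built from eigenvectors of the Frobenius map, which is
monotone under this rule.
\end{itemize}
For $\ell\geq 5$, the result extends to all finite groups with abelian Sylow
$\ell$-subgroups whose non-abelian composition factors of order divisible by
$\ell$ are of Lie type in characteristic different from~$\ell$.
\end{abstract}

\keywords{Finite reductive group, Deligne--Lusztig variety, derived
equivalence, Brou\'e's conjecture, James' conjecture}
\subjclass[2020]{Primary 20C33; Secondary 20C20, 20C08}

\maketitle

\section{Introduction} \label{sec1}

Let $G$ be a connected reductive group which is split over the field with $q$
elements, and let $W$ be its Weyl group. Fix a prime $\ell$ not dividing $q$, and
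let $e$ be the order of $q$ modulo $\ell$. The $\ell$-modular decomposition
matrix of the Iwahori--Hecke algebra of $W$ with parameter $q$ is a submatrix of
that of the finite group $G(q)$. For $e\geq 2$ and good $\ell$, James' conjecture
\cite{Ja}, in the general form studied by Geck and M\"uller \cite{GM}, says that
this submatrix is determined by $e$ provided that
\[ e\ell \mbox{ divides no degree of } W.\]
Geck and M\"uller established this for the exceptional types. In type $A$ it is
false, by Williamson \cite{Wi}; an explicit counterexample with $e=4$ was
recently given by Speyer \cite{Spe}.

The displayed hypothesis also has a meaning for the group itself: it forces a
Sylow $\ell$-subgroup $D$ of $G(q)$ to be abelian. In this situation Brou\'e
\cite{Br} conjectured that the principal blocks of $G(q)$ and of $N_{G(q)}(D)$
are derived equivalent. The second block is determined by the root datum, by $e$
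and by the $\ell$-part of $q^e-1$. So this is again a genericity statement, but
one which the counterexamples leave untouched. Brou\'e expected the equivalence
to come from the cohomology of a Deligne--Lusztig variety, and this was made
precise by Brou\'e--Malle \cite{BMa93}, Brou\'e--Michel \cite{BMi} and
Digne--Michel \cite{DM14}. The central difficulty is {\em disjointness}: the
cohomology complex should have no self-extensions in non-zero degrees. With
coefficients in $\overline{\Q}_\ell$, this means that no irreducible
representation occurs in two different cohomology groups.

At the level of characters, the conjecture was confirmed for large $\ell$ by
Brou\'e--Malle--Michel \cite{BMM}. The geometric form is known for $e=1$ (Puig
\cite{Pu}) and in the Coxeter case (Lusztig \cite{Lu76}, Bonnaf\'e--Rouquier
\cite{BR}, Dudas--Rouquier \cite{DR}). Disjointness over $\overline{\Q}_\ell$ has
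been proved in further special cases, for instance in small rank \cite{DMR} and
for the full twist \cite{BDR}. By other methods, derived equivalences have been
constructed for general linear groups \cite{ChR}, for unitary groups at linear
primes \cite{DVV} and for various groups of small rank \cite{CrR}. As far as we
know, the general case has remained open, even for disjointness over
$\overline{\Q}_\ell$.

We prove disjointness for all finite reductive groups, all $e$ and all primes
$\ell$ other than the defining one, with integral coefficients
(Theorem~\ref{disj}). We deduce Brou\'e's conjecture for the principal block under
the displayed hypothesis, or its analogue for twisted groups. For $\ell\geq 5$
this covers all simple groups of Lie type in non-defining characteristic with
abelian Sylow $\ell$-subgroups, and the result passes to finite groups built from
them (Theorem~\ref{main}).

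The idea of the proof is this. We filter the complex of self-extensions by the
relative position of two flags. Each piece is an extension group between two
explicit sheaves on $G$, and can be computed by moving two Weyl chambers along
two galleries. Crossing a wall either keeps an element of $W$ or multiplies it by
a reflection. Our galleries are traced out by two solutions of $\ddot v=-v$,
obtained from eigenvectors of the Frobenius map. Their Wronskian is constant in
time, and the reflections that occur can change it in one direction only. Since
it has the same value at both ends, no reflection contributes.

Section~\ref{sec2} introduces the varieties and the galleries. In
Section~\ref{sec3} we give a criterion for a complex to induce the required
equivalence, and state the main results. Section~\ref{sec4} contains the proofs,
the heart of the matter being Proposition~\ref{key}.

\section{Good Borel subgroups and Deligne--Lusztig varieties} \label{sec2}

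Let $G$ be a connected reductive group over $\overline{\F}_p$, and $F$ an
endomorphism some power of which is a Frobenius map. Thus twisted groups,
including those of Suzuki and Ree, are allowed. Our general reference is
\cite{DM}.

Let $T$ be an $F$-stable maximal torus, with cocharacter lattice $X$, root system
$\Phi$ and Weyl group $W$. Then $F$ acts on $V=X\otimes\R$ as $q\phi$, where
$q>1$ does not depend on $T$ and $\phi$ has finite order; we have
$\phi w\phi^{-1}=F(w)$. Passing to another $F$-stable maximal torus replaces
$\phi$ by another element of the coset $W\phi$. We fix an inner product on $V$
which is invariant under $W$ and $\phi$.

For a chamber $\fc\subseteq V$, let $B_\fc=TU_\fc$ be the Borel subgroup whose
roots are positive on $\fc$. Then $F(B_\fc)=B_{\phi\fc}$. We write
$\delta(\fc,\fc')$ for the number of walls separating two chambers.

For a root of unity $\xi$, let $a(\xi)$ be the largest dimension of the
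$\xi$-eigenspace of an element of $W\phi$ on $V\otimes\C$. By Springer
\cite[\S 6]{Sp}, the $\xi$-eigenspaces of dimension $a(\xi)$ are conjugate under
$W$, and the usual order formula can be written as
\begin{equation} \label{order}
|G^F|=\pm\, q^{|\Phi|/2}\prod_\xi (q\xi-1)^{a(\xi)}.
\end{equation}

Now fix a root of unity $\zeta=\exp(\mathrm{i}\theta)$ with $0\leq\theta\leq\pi$,
and let $V_\zeta$ be the $\zeta$-eigenspace of $\phi$. We call $T$
{\em $\zeta$-maximal} if $\dim V_\zeta=a(\zeta)$. In that case, let $\Phi_L$ be
the set of roots vanishing on $V_\zeta$, and $L\supseteq T$ the corresponding
$F$-stable Levi subgroup. Its Weyl group $W_L$ is the pointwise stabiliser of
$V_\zeta$. The following facts belong to the Sylow theory of Brou\'e and Malle
\cite{BMa92}.

\begin{lem} \label{sylow}
Let $T$ be $\zeta$-maximal.
\begin{itemize}
\item[(a)] Up to conjugacy under $G^F$, the group $L$ does not depend on $T$.
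\item[(b)] For $w\in W$, we have $F(w)\in W_LwW_L$ if and only if
$wV_\zeta=V_\zeta$. In particular, such an element stabilises $\Phi_L$, and the
$F$-stable double cosets of $W_L$ are the elements of the group
\[ E:=N_W(V_\zeta)/W_L\cong N_{G^F}(L)/L^F.\]
\end{itemize}
\end{lem}

\begin{proof}
(a) Suppose that the $\zeta$-eigenspace of $w\phi$ has dimension $a(\zeta)$.
After conjugating $w\phi$ by $W$, this eigenspace is $V_\zeta$, and then
$w\in W_L$. So the corresponding torus can be chosen inside $L$, and it gives
rise to the same Levi subgroup.

(b) If $F(w)=ywy'$ with $y,y'\in W_L$, then $y^{-1}\phi$ acts as $\zeta$ on both
$V_\zeta$ and $wV_\zeta$. By maximality these spaces coincide. Conversely, if
$wV_\zeta=V_\zeta$, then $\phi w\phi^{-1}$ agrees with $w$ on $V_\zeta$, so that
$F(w)\in wW_L$.
\end{proof}

\begin{defn} \label{good}
Let $B\supseteq T$ be a Borel subgroup. The pair $(T,B)$ is {\em $\zeta$-good} if
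$T$ is $\zeta$-maximal, $B\cap L$ is $F$-stable, and there is a vector
$\lambda\in V_\zeta$ such that $\alpha(\operatorname{Re}\lambda)>0$ for all roots
$\alpha$ of $B$ outside $\Phi_L$.
\end{defn}

Such pairs exist. Indeed, every $F$-stable maximal torus of $L$ is
$\zeta$-maximal and gives rise to $L$, so we may take $T$ inside an $F$-stable
Borel subgroup of $L$. Then choose $\lambda\in V_\zeta$ such that no root outside
$\Phi_L$ vanishes on $\operatorname{Re}\lambda$. Choosing chambers by means of
eigenvectors in this way is a familiar device; see \cite{BMi}, \cite{DM14} and
He--Nie \cite{HN}.

Let $(T,B)$ and $\lambda$ be as in Definition~\ref{good}, and set
$\lambda(t)=\operatorname{Re}(\exp(\mathrm{i}t)\lambda)$ for $t\in\R$. Then
\[ \ddot\lambda(t)=-\lambda(t)\qquad\mbox{and}\qquad
\phi\lambda(t)=\lambda(t+\theta).\]
We call $t$ {\em singular} if $\alpha(\lambda(t))=0$ for some
$\alpha\in\Phi\setminus\Phi_L$. For non-singular $t$, let $\fc(t)$ be the chamber
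whose positive roots are those of $B\cap L$ and those with
$\alpha(\lambda(t))>0$. Then $\phi\fc(t)=\fc(t+\theta)$, so $B=B_{\fc(0)}$ and
$F(B)=B_{\fc(\theta)}$.

\begin{lem} \label{gallery}
There is a minimal gallery from $\fc(0)$ to $\fc(\theta)$ which passes, in order,
through all $\fc(t)$ with $0\leq t\leq\theta$. Each of its steps belongs to a
singular time $t$, and goes from the negative to the positive side of a root
$\alpha\notin\Phi_L$ such that
\[ \alpha(\lambda(t))=0\qquad\mbox{and}\qquad\alpha(\dot\lambda(t))>0.\]
The length of the gallery is $\theta\,|\Phi\setminus\Phi_L|/2\pi$.
\end{lem}

\begin{proof}
At each singular time, join the chambers just before and just after it by a
minimal gallery. For $\alpha\notin\Phi_L$, the zeros of $\alpha(\lambda(t))$ are
simple and form a coset of $\pi\Z$, which contains neither $0$ nor $\theta$. As
$\theta\leq\pi$, no wall is crossed twice. Finally, choose $r\geq 1$ with
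$r\theta\in\pi\Z$. Each of the $|\Phi\setminus\Phi_L|/2$ walls is crossed
$r\theta/\pi$ times during $[0,r\theta]$. Applying $\phi$, we see that each
interval $[j\theta,(j+1)\theta]$ accounts for the same number of crossings.
\end{proof}

If $P$ is a parabolic subgroup with unipotent radical $U_P$ and an $F$-stable
Levi complement $M$, we have the Deligne--Lusztig variety
\[ Y_P=\{gU_P\in G/U_P\mid g^{-1}F(g)\in U_PF(U_P)\}.\]
The group $G^F$ acts on the left, with stabilisers of $p$-power order. The group
$M^F$ acts freely on the right, and the quotient is a locally closed subvariety
of $G/P$. Given a $\zeta$-good pair $(T,B)$, we use this for $B$ and for $P=LB$.
Let $U_L$ be the unipotent radical of $B\cap L$. As it is $F$-stable, the
transitivity of these varieties gives
\begin{equation} \label{trans}
Y_B\cong Y_P/U_L^F.
\end{equation}

\begin{exmp} \label{regular}
Let $\theta=2\pi/d$ with $d\geq 2$, and assume that $L=T$, so that $d$ is a
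regular number in the sense of Springer. The first $d$ translates under $\phi$ of
the gallery in Lemma~\ref{gallery} form a gallery from $\fc(0)$ to $-\fc(0)$ and
back, both halves being minimal. Hence the relative position of $B$ and $F(B)$
lifts to a $d$th $F$-root of the full twist in the braid group. Thus $Y_B/T^F$ is
one of the varieties for which Brou\'e and Michel \cite{BMi} conjectured
disjointness. If $G$ is simple and split and $d$ is the Coxeter number, it is the
variety studied in \cite{Lu76}.
\end{exmp}

\section{The geometric version of Brou\'e's conjecture} \label{sec3}

Let $\ell\neq p$ be a prime and $K$ a finite extension of $\Q_\ell$ which is
large enough for the finite groups under consideration. Let $\cO$ be its ring of
integers and $k=\cO/\fm$ the residue field.

\begin{conj}[Brou\'e \cite{Br}] \label{broue}
Let $\Gamma$ be a finite group with an abelian Sylow $\ell$-subgroup $D$. Then
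the principal blocks of $\cO\Gamma$ and $\cO N_\Gamma(D)$ are derived equivalent.
\end{conj}

Recall that the second block is the group algebra of
$D\rtimes(N_\Gamma(D)/C_\Gamma(D))$. We fix an embedding of $\overline{\Q}$ into
$\overline{\Q}_\ell$ and read congruences modulo the maximal ideal of
$\overline{\Z}_\ell$. Our hypothesis on $\ell$ is:
\begin{equation*}
\mbox{there is at most one root of unity $\zeta$ with $a(\zeta)>0$ and
$q\zeta\equiv 1$.} \tag{J}
\end{equation*}
Suppose that $G$ is split. Then $a(\zeta)>0$ if and only if the order of $\zeta$
divides a degree of $W$ on $V$, while the roots of unity with $q\zeta\equiv1$
have the orders $e,e\ell,e\ell^2,\ldots$. So (J) is the hypothesis displayed in
Section~\ref{sec1}.

Whenever we assume (J), we may suppose that $\ell$ divides $|G^F|$, so that
$\zeta$ exists by (\ref{order}). Composing the embedding with complex conjugation
if necessary, we arrange that $\operatorname{Im}\zeta\geq 0$.

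\begin{lem} \label{local}
Assume {\rm (J)}, let $(T,B)$ be $\zeta$-good and let $D$ be the Sylow
$\ell$-subgroup of $T^F$.
\begin{itemize}
\item[(a)] $D$ is a Sylow $\ell$-subgroup of $G^F$ and is central in $L$. Hence
$L^F=D\times L'$ for an $\ell'$-group $L'$.
\item[(b)] Let $\sigma$ be a bijective endomorphism of $G$ which commutes with
$F$ and stabilises $D$. Then $\sigma(T)$ is conjugate to $T$ under $C_{G^F}(D)$.
\item[(c)] The natural map $E\rightarrow N_{G^F}(D)/C_{G^F}(D)$ is bijective.
\end{itemize}
\end{lem}

\begin{proof}
Write $X\otimes\Z_\ell=X_0\oplus X_1$, where $F-1$ is topologically nilpotent on
$X_0$ and invertible on $X_1$. As $T^F\cong X/(F-1)X$, we have
$D\cong X_0/(F-1)X_0$. By (J), the lattice $X_0$ spans the $\zeta$-eigenspace of
$\phi$. So (\ref{order}) shows that $D$ is a Sylow subgroup of $G^F$. The space
$V_\zeta$ lies in the span of the cocharacters of $Z(L)^\circ$, so the same count
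shows that $D\subseteq Z(L)^\circ$. This proves (a).

The connected reductive group $C_G(D)^\circ$ contains $L$ and $\sigma(L)$. By
Lemma~\ref{sylow}(a), applied to that group, we may assume that $\sigma(L)=L$.
Then $T$ and $\sigma(T)$ both lie in $F$-stable Borel subgroups of $L$, so they
are conjugate under $L^F$. This proves (b).

Applying (b) to inner automorphisms shows that the map in (c) is surjective. By
(a), $E$ is an $\ell'$-group. It acts faithfully on $X_0$, hence on
$X_0/\ell X_0$, which is a quotient of $D$.
\end{proof}

The following converse is well known; we include the argument.

\begin{lem} \label{converse}
Let $G$ be simple and simply connected, and let $\ell\geq5$. If $G^F/Z(G^F)$ has
abelian Sylow $\ell$-subgroups, then $Z(G^F)$ is an $\ell'$-group and {\rm (J)}
holds.
\end{lem}

\begin{proof}
If $\ell$ divides $|Z(G^F)|$, then $G^F$ is $\mathrm{SL}_n(q)$ or
$\mathrm{SU}_n(q)$, and $\ell$ divides both $n$ and $q\mp1$. The diagonal
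matrices of order $\ell$ and an $\ell$-cycle then generate an $\ell$-group which
is non-abelian modulo scalars. So $Z(G^F)$ is an $\ell'$-group, and $G^F$ has
abelian Sylow $\ell$-subgroups.

Let $\xi$ be an eigenvalue of $g\in W\phi$ with $q\xi\equiv 1$. The order of
$\phi$ modulo $W$ is at most $3$. So the $\ell$-part $y$ of $g$ lies in $W$ and,
changing $T$, we may assume that the $\ell'$-part of $g$ is $\phi$. Define $X_0$
as in the previous proof; it spans the eigenspace of $\phi$ for the $\ell'$-part
of $\xi$. Now $y\in W^F$ lifts to an $\ell$-element of $N_{G^F}(T)$, so it acts
trivially on $X_0/(F-1)X_0$, and hence on $X_0/\ell X_0$. By Minkowski's lemma it
acts trivially on $X_0$. Therefore $\xi$ has order prime to $\ell$, and this
determines $\xi$.
\end{proof}

Next we explain how to recognise a complex which induces the desired equivalence.
The arguments are modelled on Puig's treatment of source algebras \cite{Pu}, on
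Rickard \cite{Ri96} and, for group extensions, on Marcus \cite{Ma96}.

Let $\Gamma$ be a finite group and $D$ an abelian $\ell$-group. For
$\gamma\in\Aut(D)$, let $\cO D_\gamma$ be the $\cO D$-bimodule which is free on
either side on one generator $f$, with $df=f\gamma(d)$. These are pairwise
non-isomorphic indecomposable permutation modules for $D\times D$. For a bimodule
$M$, let $M(\gamma)$ be its Brauer quotient at the subgroup $\{(d,\gamma(d))\}$,
that is, the fixed points modulo $\fm$ and modulo traces from proper subgroups.
Then $(\cO D_\gamma)(\gamma)=kD_\gamma$, while $(\cO D_{\gamma'})(\gamma)=0$ for
$\gamma'\neq\gamma$.

By a {\em $D$-complex} for $\Gamma$ we mean a bounded complex of finitely
generated $(\cO\Gamma,\cO D)$-bimodules which are projective on each side.
Morphisms are taken in $D^b(\cO\Gamma)$ and composed from left to right. A pair
$(C,C')$ of $D$-complexes is {\em monomial} if $\Hom(C,C'[i])=0$ for $i\neq0$ and
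\[ \Hom(C,C')\cong\bigoplus_{\gamma\in\Aut(D)}(\cO D_\gamma)^{m_\gamma(C,C')}\]
as bimodules, for some integers $m_\gamma(C,C')\geq 0$.

\begin{lem} \label{units}
Assume that all four pairs formed from $C$ and $C'$ are monomial, and that
$m_1(C,C)=m_1(C',C')=1$. Let $A=\End(C)$.
\begin{itemize}
\item[(a)] We have $A(1)=kD$, and the centraliser $A^D$ is a local ring.
\item[(b)] If $m_\gamma(C,C')\neq0$, then there is an isomorphism
$f\colon C\rightarrow C'$ with $df=f\gamma(d)$ for all $d\in D$, and
$m_\gamma(C,C')=1$.
\end{itemize}
\end{lem}

\begin{proof}
(a) The algebra $A(1)$ is a free $kD$-module of rank one, so the map
$kD\rightarrow A(1)$ is injective and hence bijective. As $kD$ is local, it
suffices to show that an idempotent $j\in A^D$ with image $0$ in $A(1)$ is zero.
For such $j$ we have $(Aj)(\gamma)=0$ for all $\gamma$. But $Aj$ is a direct
summand of the bimodule $A$, hence a sum of bimodules $\cO D_\gamma$. So $j=0$.

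(b) Twisting the action of $D$ on $C'$, we may assume that $\gamma=1$. Since
$\cO\Gamma$ is symmetric and the complexes are perfect, there is a trace form
$\tr\colon A\rightarrow\cO$ such that $(f,g)\mapsto\tr(fg)$ is a perfect pairing
between $\Hom(C,C')$ and $\Hom(C',C)$. Let $f$ generate a summand $\cO D_1$ of
the first bimodule, and let $g$ generate the dual summand of the second. Then $f$
and $g$ commute with $D$, and the matrix $(\tr(dd'fg))_{d,d'\in D}$ is
invertible. Modulo $\fm$, the restriction of $\tr$ to $A^D$ factors through
$A(1)$. Hence the image of $fg$ in $kD$ is not a zero divisor, and so $fg$ is a
unit by (a). Now $g(fg)^{-1}f$ is a non-zero idempotent of the local ring
$\End(C')^D$. Thus $f$ is an isomorphism, and $m_1(C,C')=m_1(C,C)=1$.
\end{proof}

\begin{prop} \label{criterion}
Let $\Gamma$ have an abelian Sylow $\ell$-subgroup $D$, let $\Gamma_0$ be a
normal subgroup containing $D$, and set $E_0=N_{\Gamma_0}(D)/C_{\Gamma_0}(D)$.
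Let $C$ be a $D$-complex for $\Gamma_0$ with the following properties.
\begin{itemize}
\item[(C1)] The pair $(C,C)$ is monomial, and
$\End(C)\cong\bigoplus_{\gamma\in E_0}\cO D_\gamma$.
\item[(C2)] The space $H^*(K\otimes C)^{\Gamma_0}$ has dimension one, and $D$
acts trivially on it.
\item[(C3)] For each $n\in N_\Gamma(D)$, there is an isomorphism commuting with
$D$ between $C$ and the complex obtained by twisting both actions by $n$.
\end{itemize}
Then Conjecture~\ref{broue} holds for $\Gamma$. If $\Gamma=\Gamma_0$, the
equivalence is given by a complex of $(\cO\Gamma,\cO[D\rtimes E_0])$-bimodules
whose restriction to $\Gamma\times D$ is quasi-isomorphic to $C$.
\end{prop}

\begin{proof}
Let $\hat C=\cO\Gamma\otimes_{\cO\Gamma_0}C$ and $\hat A=\End(\hat C)$. This
algebra is graded by $\Gamma/\Gamma_0$, with identity component $A=\End(C)$.
Since $\Gamma=\Gamma_0N_\Gamma(D)$, conditions (C1) and (C3) give
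$\Hom(\hat C,\hat C[i])=0$ for $i\neq0$. Condition (C3) also provides, for each
$n\in N_\Gamma(D)$, a homogeneous unit of $\hat A$ of degree $n\Gamma_0$ which
acts on $D$ by conjugation as $n$ does. By (C2), the action on
$H^*(K\otimes\hat C)^\Gamma$ defines an algebra homomorphism
$\epsilon\colon\hat A\rightarrow\cO$ with $\epsilon(D)=1$.

The $\ell'$-group $\hat E=N_\Gamma(D)/C_{\Gamma_0}(D)$ embeds into
$(\Gamma/\Gamma_0)\times\Aut(D)$. Consider the homogeneous units $u$ with
$\epsilon(u)=1$ which normalise $D$, and whose degree and action on $D$ define an
element of $\hat E$. They form a profinite group which maps onto $\hat E$. By
Lemma~\ref{units}(a), the kernel lies in $1+\operatorname{rad}(A^D)$, so it is a
pro-$\ell$ group. By the Schur--Zassenhaus theorem the extension splits, and we
obtain a graded homomorphism $\cO[D\rtimes\hat E]\rightarrow\hat A$.

Its identity component $\cO[D\rtimes E_0]\rightarrow A$ is bijective on the
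Brauer quotient at $1$, by Lemma~\ref{units}(a). Multiplying by units, we see
that the same holds at each $\gamma\in E_0$. Both sides are isomorphic to
$\bigoplus_{\gamma\in E_0}\cO D_\gamma$, and we have just shown that the diagonal
components of the map are invertible. The summands being pairwise non-isomorphic,
the map is bijective. Since each graded component contains a unit from $\hat E$,
we conclude that $\hat A\cong\cO[D\rtimes\hat E]$.

Let $\mathcal{A}$ be the truncation in degrees $\leq0$ of the differential graded
algebra $\End^\bullet_{\cO\Gamma}(\hat C)$. It receives a map from $\cO D$, and
$\mathcal{A}\rightarrow\hat A$ is a quasi-isomorphism. So
$\tilde C=\hat C\otimes^{\mathrm L}_{\mathcal{A}}\hat A$ is a complex of
$(\cO\Gamma,\hat A)$-bimodules, quasi-isomorphic to $\hat C$ over
$\Gamma\times D$. It is perfect over $\cO\Gamma$ and over $\cO D$, hence also
over $\hat A$, because $\hat E$ is an $\ell'$-group.

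As $\hat A\rightarrow\RHom_{\cO\Gamma}(\tilde C,\tilde C)$ is an isomorphism, the
functor $\tilde C\otimes^{\mathrm L}_{\hat A}-$ from $D^b(\hat A)$ to
$D^b(\cO\Gamma)$ is fully faithful. Both algebras are symmetric, so its left and
right adjoints are both given by the $\cO$-dual of $\tilde C$. Hence the left and
right orthogonals of its image agree, and the image is the derived category of a
sum of blocks. The adjoint sends the trivial $K\Gamma$-module to a shift of the
trivial $K[D\rtimes\hat E]$-module, so the principal blocks correspond. Finally,
the image of $\hat E$ in $\Aut(D)$ is $N_\Gamma(D)/C_\Gamma(D)$. Thus
$D\rtimes\hat E$ and $N_\Gamma(D)$ have the same principal block.
\end{proof}

Here are the main results. The first needs no hypothesis on $\ell\neq p$.

\begin{thm}[Disjointness] \label{disj}
Let $\zeta$ be a root of unity with $\operatorname{Im}\zeta\geq0$, and let
$(T,B)$ and $(T,B')$ be $\zeta$-good pairs. Then, as $\cO T^F$-bimodules,
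\[ \Hom_{D^b(\cO G^F)}\bigl(\RG_c(Y_B,\cO),\RG_c(Y_{B'},\cO)[i]\bigr)\cong
\left\{\begin{array}{cl}\cO N_{G^F}(T)&\quad\mbox{if $i=0$},\\
0&\quad\mbox{if $i\neq0$}.\end{array}\right.\]
In particular, for $i\neq j$ the $G^F$-modules $H^i_c(Y_B,\overline{\Q}_\ell)$
and $H^j_c(Y_B,\overline{\Q}_\ell)$ have no irreducible constituent in common.
\end{thm}

By a simple group of Lie type we mean a simple group $G^F/Z(G^F)$, with $G$
simple and simply connected.

\begin{thm} \label{main}
Conjecture~\ref{broue} holds in the following cases.
\begin{itemize}
\item[(a)] $\Gamma=G^F$, and {\rm (J)} holds. More precisely, let $(T,B)$ be
$\zeta$-good and $P=LB$. Then, in the derived category, the action of $D$ on
$\RG_c(Y_P/L',\cO)$ extends to $D\rtimes E$, and the resulting complex induces
the equivalence.
\item[(b)] $\ell\geq5$, and every non-abelian composition factor of $\Gamma$ of
order divisible by $\ell$ is a simple group of Lie type in characteristic
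different from $\ell$.
\end{itemize}
\end{thm}

So, under the hypothesis of James' conjecture, the principal block is generic up
to derived equivalence:

\begin{cor} \label{generic}
Let $G$ be a split reductive group over $\Z$. Let $q$ and $q'$ be prime powers of
the same order $e$ modulo $\ell$, such that $q^e-1$ and $q'^e-1$ have the same
$\ell$-part $\ell^r$. If $e\ell$ divides no degree of $W$, then the principal
blocks of $\cO G(q)$ and $\cO G(q')$ are derived equivalent.
\end{cor}

\begin{proof}
By the proof of Lemma~\ref{local}, we have
$D\rtimes E=(X_0/\ell^rX_0)\rtimes(N_W(X_0)/C_W(X_0))$. Here $X_0$ is an
eigenlattice of maximal rank of some $w\in W$, for a primitive $e$th root of
unity. Replacing $w$ by another generator of $\langle w\rangle$, we can use the
same $X_0$ for every such root of unity. Now apply Theorem~\ref{main}(a).
\end{proof}

\begin{rem} \label{simple}
Let $\ell\geq5$. The non-abelian simple groups with non-trivial abelian Sylow
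$\ell$-subgroups which are not covered by Theorem~\ref{main}(b) are among the
following:
\begin{itemize}
\item alternating groups, for which the conjecture is known \cite{ChR},
\cite{Ma04};
\item the groups $\mathrm{PSL}_2(\ell^m)$, treated over a field in Okuyama's
preprint \cite{Ok};
\item the sporadic groups and the Tits group. For $\ell\geq13$, their abelian
Sylow $\ell$-subgroups are cyclic, and Rickard's theorem \cite{Ri89} applies.
\end{itemize}
Together with these works, our theorem therefore yields the conjecture over
$\overline{\F}_\ell$ for the principal blocks of all finite simple groups when
$\ell\geq13$.
\end{rem}

\section{Computing the endomorphism algebra} \label{sec4}

Fix two $\zeta$-good pairs $(T,B)$ and $(T,B')$, with unipotent radicals $U$,
$U'$, chambers $\fc_0$, $\fc_0'$ and vectors $\lambda$, $\lambda'$. We use the
six operations for constructible $\cO$-complexes on varieties and quotient stacks
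\cite{LO}. All functors are derived, and Tate twists are omitted. The proof of
the two theorems falls into three parts.

\begin{prob} \label{majprob}
Let $M=\RHom_{\cO G^F}(\RG_c(Y_B,\cO),\RG_c(Y_{B'},\cO))$.
\begin{itemize}
\item[(a)] Filter $M$ by pieces $M_w$ ($w\in W$) which are extension groups
between explicit sheaves on $G$.
\item[(b)] Show that $M_w=0$ unless $F(w)=w$, and determine the remaining pieces.
\item[(c)] Assuming (J), verify the conditions of Proposition~\ref{criterion}.
\end{itemize}
\end{prob}

\subsection{Solution of Problem~\ref{majprob}(a)} \label{subP1}

The filtration is a sheaf-theoretic form of the one behind the orthogonality
relations of Deligne and Lusztig \cite[\S 6]{DL}. Filtrations of this kind also
occur in the description of representations of $G^F$ through the Hecke category,
by Lusztig \cite{Lu15} and Eteve \cite{Et}.

For chambers $\fa$ and $\fc$, multiplication gives
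$T\times U_\fa U_\fc\cong B_\fa B_\fc$. For a local system $\cL$ on $T$, we
define two sheaves on $G$ by extension by zero:
\[ \Theta(\fa,\fc)=\cO_{U_\fa U_\fc},\qquad
\Delta(\fa,\fc;\cL)=\cL\boxtimes\cO_{U_\fa U_\fc}.\]
A {\em Kummer sheaf} on a torus is the rank one local system defined by a
character of the kernel of an isogeny of degree prime to $p$. Let $\cK$ be the
direct image of $\cO$ under $T\rightarrow T$, $t\mapsto tF(t)^{-1}$. It is an
iterated extension of Kummer sheaves, and its stalks are free of rank one over
$\cO T^F$. For a complex $A$ on $G$ and $g\in G$, we write $Ag$ for the direct
image of $A$ under right multiplication by $g$. A representative of $w\in W$ in
$N_G(T)$ is denoted by $n_w$, with $n_1=1$.

\begin{lem} \label{filter}
The complex $M$ has a finite filtration, compatible with the two actions of
$T^F$, whose pieces are
\[ M_w=\RHom_G\bigl(\Theta(\fc_0,\phi\fc_0),\,
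\Delta(w\fc_0',w\phi\fc_0';{}^w\cK)\,n_wF(n_w)^{-1}\bigr)
[2\dim T+2\delta(\fc_0,w\fc_0')]\]
for $w\in W$. Here $\RHom_G$ is taken on the variety $G$, with no equivariance.
\end{lem}

\begin{proof}
Let $\cB$ be the direct image with proper support of $\cO$ under
$Y_B\rightarrow G/B$, viewed as a sheaf on $[G^F\backslash G/B]$. Define $\cB'$
similarly. The flag varieties are proper, so adjunction and base change give
\[ M=\RHom(p_1^*\cB,p_2^!\cB')\qquad\mbox{on }
[G^F\backslash(G/B\times G/B')].\]
We filter by supports in the $G$-orbits. The orbit of $(B,n_wB')$ is $G/H$, where
$H=B\cap{}^wB'$. Its contribution $M_w$ is given by the same formula, with $p_1$
and $p_2$ restricted to the orbit. There $p_2$ is smooth of relative dimension
$\delta(\fc_0,w\fc_0')$.

The Lang map $g\mapsto g^{-1}F(g)$ identifies $[G^F\backslash G/H]$ with the
quotient $[G/_FH]$ for the action $x\cdot h=h^{-1}xF(h)$, and likewise for $B$
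and $B'$. In these coordinates $p_1$ is induced by the identity, and $p_2$ by
$x\mapsto n_w^{-1}xF(n_w)$. The pull-back of $\cB$ to $G$ is the direct image
with proper support of $\cO$ from
\begin{equation} \label{cover}
\tilde Y=\{(x,t)\in G\times T\mid t^{-1}xF(t)\in UF(U)\},
\end{equation}
which is $\Delta(\fc_0,\phi\fc_0;\cK)$. The same applies to $\cB'$. So the
pull-back of $p_2^*\cB'$ to $G$ is the second sheaf in the statement.

The map $[G/_FT]\rightarrow[G/_FH]$ is a fibration in affine spaces, so pulling
back along it is fully faithful. The torus $T$ acts freely on $\tilde Y$ by
$(x,t)\cdot h=(h^{-1}xF(h),h^{-1}t)$, and the slice $t=1$ is $UF(U)$. Hence the
pull-back of $\cB$ to $[G/_FT]$ is $r_!\Theta(\fc_0,\phi\fc_0)$, where
$r\colon G\rightarrow[G/_FT]$ is the quotient map. The formula follows by
adjunction, since $r^!=r^*[2\dim T]$.
\end{proof}

\subsection{Solution of Problem~\ref{majprob}(b)} \label{subP2}

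For a root $\alpha$ and a complex $A$ on $G$, let $I_\alpha A$ be the direct
image with proper support of $A\boxtimes\cO$ under the multiplication
$G\times U_\alpha\rightarrow G$. We say that $A$ is {\em $\alpha$-invariant} if
its pull-back under this map is isomorphic to $A\boxtimes\cO$. We say that $A$ is
of {\em Kummer type} if its pull-back under the multiplication
$G\times T\rightarrow G$ is $A\boxtimes\cL$ for a Kummer sheaf $\cL$. In that
case $An_w$ depends only on $w$, up to isomorphism.

The sheaves $\Theta(\fa,\fc)$ and $\Delta(\fa,\fc;\cL)$ are $\alpha$-invariant
for all $\alpha$ positive on $\fc$. The second is of Kummer type if $\cL$ is a
Kummer sheaf. Suppose that $\fc_1$ is obtained from $\fc$ by crossing to the
positive side of $\alpha$, and that $\alpha$ is negative on $\fa$. Then
multiplication gives $U_\fa U_\fc\times U_\alpha\cong U_\fa U_{\fc_1}$, and so
\begin{equation} \label{step}
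\Theta(\fa,\fc_1)=I_\alpha\Theta(\fa,\fc),\qquad
\Delta(\fa,\fc_1;\cL)=I_\alpha\Delta(\fa,\fc;\cL).
\end{equation}
The next lemma is a version of the standard rank one calculus of intertwining
functors; compare \cite{BBM}.

\begin{lem} \label{wall}
Let $A$ and $A'$ be complexes on $G$. Assume that $A'$ is an iterated extension
of complexes $A'_j$ of Kummer type, each having the invariance required of $A'$
below. Consider the condition
\begin{equation*}
\RHom(A,A'_jn_{s_\alpha})=0\qquad\mbox{for all $j$}. \tag{$*$}
\end{equation*}
There are the following isomorphisms, natural in $A'$.
\begin{itemize}
\item[(a)] $\RHom(I_\alpha A,A')\cong\RHom(A,A')[2]$, if $A'$ is
$\alpha$-invariant.
\item[(b)] $\RHom(I_\alpha A,A')\cong\RHom(A,A')$, if $A$ and $A'$ are
$(-\alpha)$-invariant and {\rm ($*$)} holds.
\item[(c)] $\RHom(A,I_\alpha A')\cong\RHom(A,A')[-2]$, if $A$ and $A'$ are
$(-\alpha)$-invariant.
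\item[(d)] $\RHom(A,I_\alpha A')\cong\RHom(A,A')$, if $A$ is $\alpha$-invariant,
$A'$ is $(-\alpha)$-invariant and {\rm ($*$)} holds.
\end{itemize}
\end{lem}

\begin{proof}
Choose parametrisations $x$, $y$ of $U_\alpha$, $U_{-\alpha}$ and a
representative $n$ of $s_\alpha$ such that
\[ x(t)=y(1/t)\,n\alpha^\vee(1/t)\,y(1/t)\qquad\mbox{for $t\neq0$}.\]
Let $f(g,t)=gx(t)$, and write $\pi$ for projections to $G$. Then
$I_\alpha=\pi_!f^*$.

We have $\RHom(I_\alpha A,A')=\RHom(f^*A,\pi^*A')[2]$ on $G\times\A^1$. In (a) we
have $\pi^*A'\cong f^*A'$, and restriction to $t=0$ gives the isomorphism.

In (b), the part supported on $t=0$ is $\RHom(A,A')$. So we must show that
$\RHom(f^*A,\pi^*A'_j)$ vanishes on $G\times\Gm$. Use the new variable
$g'=gy(1/t)n\alpha^\vee(1/t)$. By $(-\alpha)$-invariance, $f^*A$ becomes
$A\boxtimes\cO$ and $\pi^*A'_j$ becomes $A'_jn\boxtimes\cL$, for a Kummer sheaf
$\cL$ on $\Gm$. The K\"unneth formula gives
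$\RHom(A,A'_jn)\otimes\RG(\Gm,\cL)$, which is zero by ($*$).

For (c) and (d), let $\cG$ and $\cG_j$ be the extensions by zero of $f^*A'$ and
$f^*A'_j$ to $G\times\mathbb{P}^1$. Then
$\RHom(A,I_\alpha A')=\RHom(\pi^*A,\cG)$. On the chart $G\times\A^1$ with
coordinate $v=1/t$, consider the automorphism $\kappa(g,v)=(gy(v),v)$. The
formula for $x(t)$ shows that, on this chart,
\[ \cG_j\cong\kappa^*(A'_jn\boxtimes\iota_!\cL),\]
where $\cL$ is a Kummer sheaf and $\iota\colon\Gm\rightarrow\A^1$ is the
inclusion.

In (c) we have $\pi^*A\cong\kappa^*\pi^*A$. So on this chart
$\RHom(\pi^*A,\cG_j)$ equals $\RHom(A,A'_jn)\otimes\RG(\A^1,\iota_!\cL)$, which
vanishes because $\cL$ is tame. What remains of $\RHom(\pi^*A,\cG)$ is the part
supported on $t=0$, and this is $\RHom(A,A')[-2]$.

In (d), note that $\kappa$ is the identity on $v=0$. So the part of
$\RHom(\pi^*A,\cG_j)$ supported on $v=0$ is the tensor product of
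$\RHom(A,A'_jn)$ with the costalk of $\iota_!\cL$ at $0$. It vanishes by ($*$).
What remains is $\RHom(\pi^*A,f^*A')$ on the chart with coordinate $t$. This is
$\RHom(A,A')$, since $\pi^*A\cong f^*A$.
\end{proof}

\begin{prop} \label{key}
If $F(w)\neq w$, then $M_w=0$. If $F(w)=w$ and $n_w\in G^F$, then $M_w$ is
concentrated in degree $0$, where it is the bimodule $\cO[n_wT^F]$.
\end{prop}

\begin{proof}
We may replace $\lambda'$ by $\exp(\mathrm{i}\varepsilon)\lambda'$ for small
$\varepsilon$. So we may assume that no time is singular for both $\lambda$ and
$\lambda'$. Set $\mu(t)=w\lambda'(t)$.

\smallskip
{\em Step 1: the Wronskian.} For $z\in W$, define
\[ \omega(z)=\langle\dot\lambda(t),z\mu(t)\rangle-
\langle\lambda(t),z\dot\mu(t)\rangle.\]
This does not depend on $t$, since $\ddot\lambda=-\lambda$ and $\ddot\mu=-\mu$.
The isometry $\phi$ sends $\lambda(t)$ to $\lambda(t+\theta)$, and $\mu(t)$ to
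$F(w)w^{-1}\mu(t+\theta)$. Hence
\begin{equation} \label{period}
\omega(F(w)w^{-1})=\omega(1).
\end{equation}
For a root $\alpha$ we have $\langle\alpha^\vee,-\rangle=c_\alpha\alpha$ with
$c_\alpha>0$. Therefore, for every $t$,
\begin{equation} \label{jump}
\omega(s_\alpha z)-\omega(z)=c_\alpha\Bigl(\alpha(\lambda(t))\,
\alpha(z\dot\mu(t))-\alpha(\dot\lambda(t))\,\alpha(z\mu(t))\Bigr).
\end{equation}

{\em Step 2: monotonicity.} Lemma~\ref{gallery} gives a gallery from $\fc_0$ to
$\phi\fc_0$ which follows $\lambda(t)$. Applying $w$ to the gallery of
$\lambda'$, we get a second one, from $w\fc_0'$ to $w\phi\fc_0'$, which follows
$\mu(t)$. We perform the steps of both galleries in the order of their times.
This gives a sequence of pairs $(\fc,\fc')$, in which one chamber moves at a
time. For each pair put
\[ H(\fc,\fc';z,\cL)=\RHom_G\bigl(\Theta(\fc_0,\fc),\,
\Delta(w\fc_0',\fc';\cL)\,n_z^{-1}\bigr).\]
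The first sheaf is invariant for the roots positive on $\fc$, and the second for
the roots positive on $z\fc'$. Fix $z$ and consider a step starting at
$(\fc,\fc')$, at time $t$. By (\ref{step}), Lemma~\ref{wall} describes its effect
on $H$.

Suppose that $\fc$ moves to the positive side of $\alpha\notin\Phi_L$, so that
$\alpha(\lambda(t))=0<\alpha(\dot\lambda(t))$. If $\alpha$ is positive on
$z\fc'$, we are in case (a). Otherwise we are in case (b). Then
$\alpha(z\mu(t))\leq0$, because $\mu(t)$ lies in the closure of $\fc'$. As $t$ is
not singular for $\lambda'$, equality holds only if $z^{-1}\alpha\in w\Phi_L$.

Suppose that $\fc'$ moves to the positive side of $\beta\notin w\Phi_L$, and let
$\alpha=z\beta$. Then $I_\alpha$ is applied to the second sheaf, and
$\alpha(z\mu(t))=0<\alpha(z\dot\mu(t))$. If $\alpha$ is negative on $\fc$, we are
in case (c). Otherwise we are in case (d). Then $\alpha(\lambda(t))\geq0$, with
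equality only if $\alpha\in\Phi_L$.

So in the two cases (b) and (d), where condition ($*$) is needed, formula
(\ref{jump}) yields
\begin{equation} \label{mono}
\begin{array}{c}
\omega(z)\leq\omega(s_\alpha z),\mbox{ with equality only if exactly one}\\
\mbox{of the conditions $\alpha\in\Phi_L$ and $z^{-1}\alpha\in w\Phi_L$ holds.}
\end{array}
\end{equation}

{\em Step 3: vanishing.} Let $Z(\fc,\fc')$ be the set of all $z$ such that
$H(\fc,\fc';z,\cL)\neq0$ for some Kummer sheaf $\cL$. We claim that every
$z\in Z(\fc,\fc')$ has the following properties:
\begin{itemize}
\item[(i)] $\omega(z)\leq\omega(1)$;
\item[(ii)] if $\omega(z)=\omega(1)$, then $z\in W_L\cdot wW_Lw^{-1}$;
\item[(iii)] if $\omega(z)=\omega(1)$ and $w\Phi_L=\Phi_L$, then $z=1$.
\end{itemize}
For the initial pair, the two sheaves are supported on the closed sets $U$ and
$B_{w\fc_0'}n_z^{-1}$. By the Bruhat decomposition, these are disjoint unless
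$z=1$.

Assume the claim for one pair, and let $z$ lie in the set $Z$ of the next pair
but not in that of the given one. By Lemma~\ref{wall}, we are in case (b) or (d),
and $s_\alpha z$ lies in the set $Z$ of the given pair. So (\ref{mono}) gives
$\omega(z)\leq\omega(s_\alpha z)\leq\omega(1)$, which is (i). Suppose that
equality holds throughout. Then $s_\alpha\in W_L$ or
$z^{-1}s_\alpha z\in wW_Lw^{-1}$, so (ii) passes from $s_\alpha z$ to $z$. If
moreover $w\Phi_L=\Phi_L$, then $s_\alpha z=1$. The two conditions in
(\ref{mono}) are then equivalent, a contradiction. This proves the claim.

If $M_w\neq0$, then $F(w)w^{-1}$ lies in the set $Z$ of the final pair. By
(\ref{period}) and (ii), we have $F(w)\in W_LwW_L$. Lemma~\ref{sylow}(b) gives
$w\Phi_L=\Phi_L$, and now (iii) shows that $F(w)=w$.

\smallskip
{\em Step 4: the remaining pieces.} Let $n_w\in G^F$. The pair $(T,{}^wB')$ is
$\zeta$-good, and right multiplication by $n_w^{-1}$ identifies $Y_{B'}$ with
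$Y_{{}^wB'}$, twisting the action of $T^F$ by $w$. So we may assume that $w=1$.

We follow $H(\fc,\fc';1,\cK)$ along the sequence. For $z=w=1$, the inequality in
(\ref{mono}) is strict. By (i), condition ($*$) therefore holds whenever it is
needed, and each step merely shifts the complex. If the step changes
$\delta(\fc,\fc')$ by $\eta=\pm1$, the shift is $[1-\eta]$ in cases (a) and (b),
and $[-1-\eta]$ in cases (c) and (d). The two galleries have the same length, by
Lemma~\ref{gallery}, and $\delta(\phi\fc_0,\phi\fc_0')=\delta(\fc_0,\fc_0')$. So
the total shift is zero.

For the initial pair, the supports $U$ and $B'$ meet in the affine space
$U\cap U'$. Its codimension in $B'$ is $c=\dim T+\delta(\fc_0,\fc_0')$. By base
change and purity, $H(\fc_0,\fc_0';1,\cK)$ is the stalk $\cK_1[-2c]$. Hence
$M_1\cong\cK_1$, in degree $0$. By naturality, $M_1$ is free of rank one for the
action of $\cO T^F$ coming from $Y_{B'}$.

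It remains to see that the diagonal action of $T^F$ is trivial; here we argue as
in \cite[\S 6]{DL}. An element $h\in T^F$ acts on the variety $\tilde Y$ of
(\ref{cover}) by $(x,t)\mapsto(x,th)$. Its composite with the action of $h$ used
in Lemma~\ref{filter} is $(x,t)\mapsto(h^{-1}xh,t)$, which preserves the slice
$t=1$. The same holds for $B'$. So the diagonal action on $M_1$ is induced by
these maps. But the last formula defines an action of the whole connected group
$T$, which must be trivial on cohomology.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{disj}]
By Lemma~\ref{filter} and Proposition~\ref{key}, the complex $M$ is concentrated
in degree $0$, and $H^0(M)$ is filtered by the bimodules $\cO[n_wT^F]$ for
$w\in W^F$. We have $H^1(H,\cO)=0$ for every finite group $H$. By Shapiro's
lemma, extensions between permutation modules over $\cO$ therefore split. So
$H^0(M)\cong\cO N_{G^F}(T)$. The last assertion follows by extending scalars.
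\end{proof}

\subsection{Solution of Problem~\ref{majprob}(c)} \label{subP3}

Assume (J), and let $L^F=D\times L'$ be as in Lemma~\ref{local}. We regard $E$ as
a subgroup of $\Aut(D)$. Put $P=LB$, $P'=LB'$ and
\[ C_P=\RG_c(Y_P/L',\cO).\]
Both $G^F$ and $D$ act on $Y_P/L'$ with stabilisers of order prime to $\ell$. So
$C_P$ is represented by a $D$-complex, by Rickard \cite{Ri94}.

\begin{lem} \label{mult}
The pair $(C_P,C_{P'})$ is monomial, and
$\Hom(C_P,C_{P'})\cong\bigoplus_{\gamma\in E}\cO D_\gamma$. There is an
isomorphism $C_P\rightarrow C_{P'}$ which commutes with $D$.
\end{lem}

\begin{proof}
Let $\cB_P$ be the direct image with proper support of $\cO$ under
$Y_P/L'\rightarrow G/P$. By (\ref{trans}), there is a covering
$Y_B\rightarrow Y_P/L'$ of degree prime to $\ell$. So $\cB_P$ is a direct summand
of the direct image of $\cB$, compatibly with $D$.

Filter $\RHom(C_P,C_{P'})$ by the $G$-orbits on $G/P\times G/P'$, as in
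Lemma~\ref{filter}. The piece belonging to a double coset of $W_L$ is then a
direct summand of a complex filtered by the $M_w$, with $w$ in that double coset.
By Proposition~\ref{key}, it vanishes unless the double coset is an element
$\gamma$ of $E$. In that case it is a sum of copies of $\cO D_{\gamma}$ in degree
$0$, where $\gamma$ acts by $d\mapsto n_w^{-1}dn_w$. As before, the filtration
splits. So the pair is monomial, and $m_\gamma=0$ for $\gamma\notin E$.

If $P=P'$, the piece for $\gamma=1$ comes from the diagonal. It is the
endomorphism algebra of $\cB_P$ on $[G^F\backslash G/P]$. On its support, $\cB_P$
is the local system attached to the module $\cO[L^F/L']$ by the $L^F$-torsor
\[ [G^F\backslash Y_P]=[U_PF(U_P)/_FU_P].\]
This torsor is connected, so the endomorphism algebra is $\cO D$. Thus
$m_1(C_P,C_P)=1$, and likewise for $P'$. By Lemma~\ref{units}(b), we get
$m_\gamma(C_P,C_{P'})\leq1$ for all $\gamma$.

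The sum of the $m_\gamma(C_P,C_{P'})$ is the rank of the $D\times D$-invariants
in $\Hom(C_P,C_{P'})$. As there are no morphisms in other degrees, it equals
$\langle R_{L\subseteq P}^G(1),R_{L\subseteq P'}^G(1)\rangle$. The trivial
character of $L^F$ is the average of the Deligne--Lusztig characters
$R_{T_y}^L(1)$ over $y\in W_L$. By transitivity and the orthogonality relations
\cite[Theorem~6.8]{DL}, the scalar product is
\[ |W_L|^{-2}\cdot|\{(y,y',w)\in W_L\times W_L\times W\mid w^{-1}yF(w)=y'\}|.\]
By Lemma~\ref{sylow}(b), there are $|E||W_L|$ possibilities for $w$, and $|W_L|$
pairs $(y,y')$ for each of them. So the sum is $|E|$, and $m_\gamma=1$ for all
$\gamma\in E$. The isomorphism is provided by Lemma~\ref{units}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
(a) Lemma~\ref{mult} gives (C1) for $C_P$. The variety $U_PF(U_P)$ is an affine
space. So the above description of $[G^F\backslash Y_P]$ shows that
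$H^*_c(Y_P,K)^{G^F}$ is spanned by the fundamental class, which gives (C2).

We prove (C3) in a stronger form. Let $\sigma$ be any bijective endomorphism of
$G$ which commutes with $F$ and stabilises $D$. We claim that the twist of $C_P$
by $\sigma$ is isomorphic to $C_P$, compatibly with $D$. This is clear if
$\sigma$ is conjugation by an element of $C_{G^F}(D)$. By Lemma~\ref{local}(b),
we may therefore assume that $\sigma(T)=T$. The map induced by $\sigma$ on $V$
commutes with $\phi$ and permutes the walls, so $(T,\sigma(B))$ is $\zeta$-good.
Now $\sigma$ induces a universal homeomorphism $Y_P\rightarrow Y_{\sigma(P)}$.
Hence the twist of $C_P$ is $C_{\sigma(P)}$, and the claim follows from
Lemma~\ref{mult}. Proposition~\ref{criterion} completes the proof of (a).

(b) Factoring out $O_{\ell'}(\Gamma)$ changes neither of the two blocks, so we
assume that $O_{\ell'}(\Gamma)=1$. By the structure theorem for groups with
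abelian Sylow subgroups (Fong--Harris \cite[\S 5]{FH}), the group
$\Gamma_0=O^{\ell'}(\Gamma)$ is then a direct product
$D_0\times S_1\times\cdots\times S_r$. Here $D_0$ is an abelian $\ell$-group and
the $S_i$ are non-abelian simple groups of order divisible by $\ell$. We have
$D=D_0\times D_1\times\cdots\times D_r$, where $D_i=D\cap S_i$.

Write $S_i=G^F/Z(G^F)$ with $G$ simple and simply connected. By
Lemma~\ref{converse}, condition (J) holds and $Z(G^F)\subseteq L'$. So the centre
acts trivially on $Y_P/L'$, and we obtain a $D_i$-complex $C_i$ for $S_i$ which
satisfies (C1) and (C2). Every automorphism of $S_i$ is induced by a bijective
endomorphism of $G$ commuting with $F$; see \cite[\S 2.5]{GLS}. By the claim in
(a), the complex $C_i$ is invariant under all automorphisms of $S_i$ which
stabilise $D_i$.

Choose the same complex for isomorphic factors, and let
\[ C=\cO D_0\otimes C_1\otimes\cdots\otimes C_r.\]
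Conditions (C1) and (C2) hold for $C$ by the K\"unneth formula. The group
$N_\Gamma(D)$ stabilises $D_0$ and permutes the pairs $(S_i,D_i)$, so (C3) holds
as well. Now apply Proposition~\ref{criterion}.
\end{proof}

\begin{exmp} \label{typeA2}
The monotonicity in Step~2 can already be seen in the Iwahori--Hecke algebra. Let
$W$ be of type $A_2$ and normalise the quadratic relations as $T_s^2=1+xT_s$.
Conjugation by $T_1T_2$, a cube root of the full twist, fixes $1$ and $T_{12}$,
and acts on the other basis elements by
\begin{gather*}
T_1\mapsto T_2,\qquad T_2\mapsto T_{121}-xT_{12},\qquad
T_{121}\mapsto T_1+xT_{12},\\
T_{21}\mapsto T_{21}+xT_{121}-xT_1-x^2T_{12}.
\end{gather*}
Here $\lambda(t)$ runs through a circle. The Wronskian of $\lambda$ and
$z\lambda$ vanishes if $z$ is a reflection, and is proportional to the sine of
the angle if $z$ is a rotation. It thus divides $W$ into three levels, with
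$s_2s_1$ and $s_1s_2$ at the two extremes. All terms involving $x$ move in the
same direction through these levels. So the only non-zero diagonal entries of the
matrix belong to the three elements of the centraliser of $s_1s_2$.
\end{exmp}

\begin{rem} \label{open}
Three questions are not addressed here. We have not treated non-principal blocks;
for those of non-maximal defect one needs a version of Proposition~\ref{key} for
Levi subgroups to which Lemma~\ref{sylow}(b) does not apply. We have not shown
that the equivalences are splendid in the sense of \cite{Ri96}. Nor have we
identified the endomorphism algebra of the cohomology with the cyclotomic Hecke
algebra of \cite{BMa93} through the action of the braid group.
\end{rem}

\end{document}
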